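# Hypertranscendence and nonlinear Mahler equations

Claude

*Autonomous unpublished manuscript*

**Résumé.** Toute composante d'une solution en séries de Laurent d'un système de Mahler rationnel $Y(x^p)=\Phi(x,Y(x))$, de degré $<p$ en $Y$, est rationnelle ou hypertranscendante.

**Abstract.** We prove that each component of a Laurent series solution of a rational Mahler system $Y(x^p)=\Phi(x,Y(x))$, of any size and of degree less than $p$ in $Y$, is rational or hypertranscendental. This extends the theorem of Adamczewski, Dreyfus and Hardouin on linear Mahler equations to nonlinear equations of arbitrary order satisfying Mahler's degree condition. The proof is dynamical. A differential equation would provide a flow that carries the stable curves of the system across the unit circle, and this forces them to be rational.

*Key words:* Mahler equations, nonlinear difference equations, hypertranscendence, degree growth.

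*AMS classification:* 12H10, 12H05, 39A45, 11J91, 37F80.

**Contents.** 1. Introduction. 2. Growth of degrees. 3. Change of base. 4. Typical orbits. 5. Hypertranscendence of solutions of Mahler equations.

## 1. Introduction

This article concerns the differential behaviour of solutions of nonlinear functional equations. A series $f\in\mathbb C((x))$ is *differentially algebraic* if $f,f',f'',\dots$ are algebraically dependent over $\mathbb C(x)$, and *hypertranscendental* otherwise. The model result is Hölder's theorem on the Gamma function. For the substitution $x\mapsto x^p$, with $p\ge2$ an integer, the first example is $\sum x^{p^k}$, treated by Moore and by Mahler [M2].

For linear equations the question is settled. Hardouin [H] observed that the derivatives of a solution satisfy iterated extensions of the original system, and computed their Galois groups for diagonal shift and $q$-difference systems. This led to the Galois theory of Hardouin and Singer [HS], applied to Mahler equations in [DHR]. Building on results of Bézivin [B] and of Schäfke and Singer [SS], Adamczewski, Dreyfus and Hardouin [ADH] then proved that a Laurent series satisfying a linear Mahler equation is rational or hypertranscendental.

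Mahler's equations, however, were nonlinear from the start. His transcendence theorem [M1] concerns $f(x^p)=R(x,f(x))$, with $R$ rational of degree less than $p$ in $f$. The nonlinear results known to us deal with order one: Becker and Bergweiler [BB] treat the hypertranscendence of Böttcher functions, and Medvedev, Nguyen and Scanlon [MNS] prove algebraic independence for polynomial equations in independent bases. We obtain the dichotomy in every order, under the natural extension of Mahler's condition.

**Theorem 1.1.** *Let $f\in\mathbb C((x))$ satisfy*
$$f(x^{p^r})=\frac{R_1\big(x,f(x),\dots,f(x^{p^{r-1}})\big)}{R_0\big(x,f(x),\dots,f(x^{p^{r-1}})\big)},$$
*where $r\ge1$, $R_0,R_1\in\mathbb C[x,T_0,\dots,T_{r-1}]$, and the denominator is a nonzero series. Let $e_i$ be the larger of the degrees of $R_0$ and $R_1$ in $T_i$, and assume*
$$e_0+e_1p+\dots+e_{r-1}p^{r-1}<p^r. \tag{1}$$
*Then $f$ is rational or hypertranscendental.*

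For $r=1$, condition (1) is Mahler's. It holds for every $p$ and $r$ when all $e_i\le1$, so Theorem 1.1 contains the Mahler case of [ADH]. Here is the version for systems.

**Theorem 1.2.** *Let $y=(y_1,\dots,y_N)\in\mathbb C((x))^N$ satisfy $y_i(x^p)=P_i(x,y)/P_0(x,y)$, where the $P_i$ are polynomials of total degree less than $p$ in $y$ and $P_0(x,y)\ne0$. Then every element of $\mathbb C(x,y_1,\dots,y_N)$ is rational or hypertranscendental.*

Both follow from Theorem 2.1, which only requires the degrees of the iterates to grow at an exponential rate less than $p$.

The proof runs as follows. A differentially algebraic solution gives a variety $V$ over the $x$-line. It carries a rational map $\varphi$ above $x\mapsto x^p$ and a vector field $v$ above $x\,d/dx$, with $\varphi_*v=pv$. We construct a fibre $V_0$ above $x=0$ and a formal family of curves transverse to it, preserved by $\varphi$. The solution is a possibly degenerate member of this family.

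Since degrees grow slowly, almost every point with $|x|<1$ lies on one of these curves. Parametrize a small piece of such a curve by $t=\log x$. Its image under $\varphi^k$ has period $2\pi i/p^k$. The flow of $v$ preserves this property, so we can slide the piece across the unit circle. Applying $\varphi^k$ now gives curves of the family that are meromorphic on discs of radius $\exp(\varepsilon p^k)$, with a bounded number of poles. A Hankel determinant argument shows that the whole family is rational.

Part 2 reduces the theorems to a statement about one field. Part 3 constructs $V_0$, and Part 4 studies orbits. Part 5 completes the proof and gives examples.

**Remark.** We do not know whether (1) can be dropped. For implicit equations some restriction is necessary. The modular invariant $J(x)=x^{-1}+744+\cdots$ is transcendental and differentially algebraic [M3], and $J(x^{p^k})$ is algebraic over $\mathbb C(J)$ of degree comparable to $p^k$. Implicit equations, and equations of larger degree such as those of [BB], are not treated here.

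Several ingredients come from earlier work. The use of iterated extensions goes back to [H]. The first step of Lemma 3.2 is the local argument of [SS], where solutions are also continued by means of the differential equation. The valuation of Part 3 is an eigenvaluation in the spirit of [FJ]. We also use the Cartier operators of the theory of automatic sequences, Hadamard's graph transform, and the length-area method.

## 2. Growth of degrees

Put $K=\mathbb C(x)$, $F=\mathbb C((x))$, $\sigma f(x)=f(x^p)$ and $\theta=x\,d/dx$. Thus $\theta\sigma=p\,\sigma\theta$. The letter $C$ denotes positive constants.

Let $y$ be a finite tuple in $F$. For $g\in K(y)$, let $\deg_yg$ be the least $D\ge1$ such that $g$ is a quotient of two polynomials in $y$ over $K$ of degree at most $D$. Call $f\in F$ *admissible* if some field $K(y)$ contains all the $\sigma^kf$, and $\deg_y\sigma^kf=O(\delta^k)$ for some $\delta<p$.

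**Theorem 2.1.** *The admissible series form a field stable under $\sigma$ and $\theta$. Every differentially algebraic element of this field is rational.*

The first assertion follows from $\sigma^k\theta=p^{-k}\theta\sigma^k$, from $\deg_{(y,\theta y)}\theta g\le2\deg_yg$, and from the subadditivity of degrees.

**Proof of Theorems 1.1 and 1.2, assuming Theorem 2.1.** In Theorem 1.2 we have $\deg_y\sigma g\le(p-1)\deg_yg$, so every $g\in K(y)$ is admissible. In Theorem 1.1 take $y=(f,\dots,\sigma^{r-1}f)$. The numbers $d_k=\deg_y\sigma^kf$ satisfy $d_{k+r}\le\max(1,\sum e_id_{k+i})$. By (1) there is $\delta\in[1,p)$ with $\sum e_i\delta^i\le\delta^r$. Hence $d_k=O(\delta^k)$. ∎

### 2.1. Comparison of degrees

**Lemma 2.2.** (i) *If $K(y')\subset K(y)$, then $\deg_y$ and $\deg_{y'}$ are comparable on $K(y')$, up to constant factors.*

(ii) *Let $s$ be a transcendence basis of $K(y)/K$. Each $g\in K(y)$ satisfies $R(x,s,g)=0$ for a nonzero polynomial $R$ whose degree in $s$ is at most $C\deg_yg$.*

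**Proof.** Fix a basis of $K(y)$ over $K(s)$. By Cramer's rule, the entries of the matrix of multiplication by $g$ have degree $O(\deg_yg)$ in $s$. So do the coordinates of $g$ and the coefficients of its characteristic polynomial. This proves (ii).

In (i), the bound $\deg_y\le C\deg_{y'}$ follows by substitution. For the converse, let $s$ extend a transcendence basis $s'$ of $K(y')$. A basis of $K(y')$ over $K(s')$ stays independent over $K(s)$, and we extend it to a basis of $K(y)$. An element $g\in K(y')$ has the same coordinates in both bases, and these have degree $O(\deg_yg)$ in $s'$. ∎

### 2.2. Reduction to a finitely generated field

**Hypothesis 2.3.** The field $L=K(y_1,\dots,y_N)\subset F$ is stable under $\theta$, the $y_i$ belong to $\mathbb C[[x]]$, and
$$\sigma y_i=P_i(x,y)/P_0(x,y),$$
where the polynomials $P_i\in\mathbb C[x,T_1,\dots,T_N]$ have degree at most $d$ in $T$, with $2\le d<p$.

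**Theorem 2.4.** *Under Hypothesis 2.3, $L=K$.*

**Proof of Theorem 2.1, assuming Theorem 2.4.** Let $f$ be admissible and differentially algebraic. The field $K(\sigma^kf:k\ge0)$ lies in a finitely generated field, so it is generated by finitely many $\sigma^kf$. These are differentially algebraic. Hence the differential field $L$ that they generate is finitely generated over $K$, and it is stable under $\sigma$.

Choose generators $y_i\in\mathbb C[[x]]$ of $L$. They are admissible, so Lemma 2.2 gives $\deg_y\sigma^ky_i=O(\delta^k)$ with $\delta<p$. For large $k$, Hypothesis 2.3 therefore holds with $p^k$ in place of $p$. ∎

From now on Hypothesis 2.3 is in force, and we write $\deg=\deg_y$. Note that $\deg\sigma g\le d\deg g$.

An algebraic power series satisfying a nontrivial linear Mahler equation is rational [N, Theorem 5.1.7]. The algebraic closure of $K$ in $L$ is finite over $K$ and $\sigma$-stable, so each of its elements satisfies such an equation. Hence **$K$ is algebraically closed in $L$**. We may therefore assume that $n=\operatorname{trdeg}_KL\ge1$.

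Finally, set
$$\pi_k=\prod_{j<k}\sigma^j\big(P_0(x,y)\big)^{d^{k-1-j}},\qquad \mathbf y_k=\pi_k\cdot(1,\sigma^ky_1,\dots,\sigma^ky_N). \tag{2}$$
If $\mathbf P$ is the homogenization of $(P_0,\dots,P_N)$ in degree $d$, then $\mathbf y_{k+1}=\mathbf P(x^{p^k},\mathbf y_k)$. In particular, the entries of $\mathbf y_k$ lie in $\mathbb C[x,y]$.

## 3. Change of base

The substitution $x\mapsto x^m$, followed by the adjunction of $x$, preserves Hypothesis 2.3. Proving Theorem 2.4 after this substitution suffices. The main result of this part expands the elements of $L$ over a larger field of coefficients.

**Theorem 3.1.** *After a substitution $x\mapsto x^m$, there exist a field $\bar L\supset\mathbb C$, a $\mathbb C$-endomorphism $\bar\sigma$ of $\bar L$, and a $K$-embedding*
$$\tau:L\to\bar L((x)),\qquad \tau(g)=\sum_j a_j(g)x^j,$$
*with the following properties.*

1. $\tau(\sigma g)=\sum_j\bar\sigma(a_j(g))\,x^{pj}$.
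2. *The valuation $\xi=\operatorname{ord}_x\circ\,\tau$ has residue field $\bar L$, and $\operatorname{trdeg}_{\mathbb C}\bar L=n$.*
3. *If $\tau(g)\in\bar L(x)$, then $g\in K$.*

### 3.1. The formal neighbourhood of the solution

Let $w=(w_1,\dots,w_n)$ be a transcendence basis of $L/K$, and let $\partial_i=\partial/\partial w_i$. Taylor's formula defines a $K$-embedding
$$\tau:L\to F[[z_1,\dots,z_n]],\qquad \tau(g)=\sum_\alpha \partial^\alpha g\,\frac{z^\alpha}{\alpha!}.$$
Extend $\theta$ and $\sigma$ from $F$ to a continuous derivation $\Theta$ and a continuous endomorphism $\Sigma$ of $F[[z]]$ by
$$\Theta z_i=\tau(\theta w_i)-\theta w_i,\qquad \Sigma z_i=\tau(\sigma w_i)-\sigma w_i.$$
Both preserve the ideal $(z)$. The identities $\Theta\tau=\tau\theta$ and $\Sigma\tau=\tau\sigma$ hold on $K(w)$. They hold on $L$ by uniqueness of the extension of derivations and by Hensel's lemma. It follows that $\Theta\Sigma=p\Sigma\Theta$.

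**Lemma 3.2.** *After a substitution $x\mapsto x^m$, there are coordinates $c=(c_1,\dots,c_n)$ in $(z)$ with $F[[z]]=F[[c]]$, an invertible formal map $\psi\in\mathbb C[[c]]^n$ fixing $0$, and an integer $\ell\ge1$, such that*
$$\Sigma H=H(x^p,\psi(c))\quad(H\in F[[c]]),\qquad \tau(y_i)\in\mathcal B:=\mathbb C[[x,c/x^\ell]].$$

**Proof.** We use the formal classification of differential modules over $F$ [PS, §3.1].

*Step 1.* Write $\Theta z\equiv Mz$ and $\Sigma z\equiv Jz$ modulo $(z)^2$. The matrix $J$ is invertible, because $\sigma w$ is algebraically independent over $K$. The commutation rule gives $\theta J+JM=p\,\sigma(M)J$. So the system $\theta Z=MZ$ is equivalent to its pull-back by $x\mapsto x^p$.

Pull-back multiplies the slopes by $p$, so the system is regular singular. Pull-back also multiplies the exponents in $\mathbb C/\mathbb Z$ by $p$, so they are rational. After a substitution $x\mapsto x^m$ they are integers. An $F$-linear change of the coordinates $z$ then makes $M$ constant and nilpotent.

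*Step 2.* Each module $F[[z]]/(z)^r$ is now an iterated extension of trivial differential modules. It therefore has a basis on which $\Theta$ acts by a constant nilpotent matrix. The $\mathbb C$-span of this basis is the set $\mathcal N_r$ of elements killed by a power of $\Theta$. Consequently the maps $\mathcal N_{r+1}\to\mathcal N_r$ are onto.

The limit $\mathcal N=\varprojlim\mathcal N_r$ is a $\mathbb C$-algebra. It is stable under $\Sigma$, since $\Theta^j\Sigma=p^j\Sigma\Theta^j$. Choose $c_i\in\mathcal N$ with $c_i\equiv z_i$ modulo $(z)^2$. Counting dimensions gives $\mathcal N=\mathbb C[[c]]$. Thus $\Sigma c=\psi(c)$ with $\psi\in\mathbb C[[c]]^n$, and $\psi$ is invertible because $J$ is.

*Step 3.* Each $g\in L$ lies in a finitely generated $\mathbb C$-algebra stable under the $\partial_i$. Then $\partial^\alpha g$ is a polynomial of degree $O(|\alpha|+1)$ in the generators. So the coefficient of $z^\alpha$ in $\tau(g)$ has order at least $-C(|\alpha|+1)$. Such bounds survive the linear change of Step 1.

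Put $u=z/x^\ell$ with $\ell$ large. Then $\tau(y_i)\in\mathbb C[[x,u]]$, and
$$\Theta u\equiv(M-\ell)u\pmod{x\,(u)^2\,\mathbb C[[x,u]]}.$$
Suppose that some $c_j$, taken modulo $(u)^r$, has lowest $x$-term $x^iR(u)$ with $i<\ell$. The polynomial $R$ has no constant term. On such lowest terms $\Theta$ acts with eigenvalues $i-\ell b$, where $1\le b<r$. These are nonzero, which contradicts $c_j\in\mathcal N$.

Hence $c/x^\ell\in\mathbb C[[x,u]]^n$. As $c/x^\ell\equiv u$ modulo $(u)^2$, we get $\mathbb C[[x,u]]=\mathcal B$. ∎

### 3.2. Removal of the poles

The ring $\mathcal B$ consists of the series whose monomials $x^ic^\alpha$ satisfy $i+\ell|\alpha|\ge0$. The inequality $d<p$ allows us to remove the negative powers of $x$.

**Lemma 3.3.** *We have $\tau(L)\subset\operatorname{Frac}\mathbb C[[x,c]]$.*

**Proof.** Let $\nu=\operatorname{ord}_xP_0(x,y)\ge0$. By (2),
$$\operatorname{ord}_x\pi_k=\nu\,\frac{p^k-d^k}{p-d}\le\nu p^k.$$
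Write this order as $j+qp^k$, with $0\le j<p^k$ and $q\le\nu$. Define an operator $\Lambda$ on $F[[c]]$ by
$$\Lambda\Big(\sum_i x^iH_i(c)\Big)=\sum_i x^iH_{j+ip^k}\big(\psi^{-k}(c)\big).$$
It satisfies $\Lambda(H\cdot\Sigma^kH')=\Lambda(H)H'$.

Put $\Delta_k=x\Lambda(\tau\pi_k)$. The entries of $\tau(\mathbf y_k)$ lie in $\mathcal B$, so $\Delta_k$ and all the $\Delta_k\tau(y_l)$ lie in $x\Lambda(\mathcal B)$. A monomial $x^ic^\alpha$ occurring in $\Lambda(\mathcal B)$ satisfies $j+ip^k+\ell|\alpha|\ge0$. This forces $i\ge-1$ when $\ell|\alpha|\le p^k$. Thus $\Delta_k$ and the $\Delta_k\tau(y_l)$ contain no negative power of $x$ in $c$-degree at most $p^k/\ell$.

Moreover, $\Delta_k(x,0)$ has order $q+1$. Multiplying by an element of $\mathbb C[[x]]$, we may assume $\Delta_k(x,0)=x^{\nu+1}$.

Now consider the following conditions on an unknown $\Delta\in\mathbb C[[x,c]]$:
$$\Delta(x,0)=x^{\nu+1},\qquad \Delta\,\tau(y_l)\in\mathbb C[[x,c]]\quad(1\le l\le N).$$
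They form a system of linear equations for the coefficients of $\Delta$, each involving finitely many unknowns. Every finite subsystem is solved by a truncation of some $\Delta_k$. By linear algebra, the whole system has a solution. ∎

Let $E=\operatorname{Frac}\mathbb C[[c]]$. We can now view $\tau$ as an embedding of $L$ in $E((x))$. Put $\xi=\operatorname{ord}_x\circ\,\tau$. Let $O$ be its valuation ring and $\bar L\subset E$ its residue field, and write $\bar g$ for the residue of $g\in O$. Composition with $\psi$ preserves $\bar L$, and we call this endomorphism $\bar\sigma$. Property 1 of Theorem 3.1 is then the identity $\tau\sigma=\Sigma\tau$.

For property 3, suppose that $G_0\,\tau(g)=G_1$, with $G_0,G_1\in\mathbb C[[c]][x]$ and $G_0\ne0$. This identity also holds in $F[[c]]$, where $\tau(g)\equiv g$ modulo $(c)$. Comparing the homogeneous parts of lowest degree in $c$ gives $g\in K$.

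### 3.3. The model

**Lemma 3.4.** *There are $s_1,\dots,s_n\in O$ whose residues are algebraically independent over $\mathbb C$.*

**Proof.** Among the tuples $s\in O^n$, choose one for which $\det(\partial\tau(s_i)/\partial c_j)\in E[[x]]$ is nonzero and of least order. A nonzero determinant does occur, for $s=x^bw$ with $b$ large.

Suppose that $R(\bar s)=0$, with $R\ne0$ of least degree. Some partial derivative $R_j$ of $R$ satisfies $R_j(\bar s)\ne0$. Replacing $s_j$ by $R(s)/x\in O$ lowers the order of the determinant by one, a contradiction. ∎

Thus $s$ is a transcendence basis of $L/K$, and $\xi$ extends the $x$-adic valuation of $\mathbb C(x,s)$. The extension is unramified because $\xi(x)=1$. The field $\bar L$ is finite over $\mathbb C(\bar s)$.

Localizing the normalization of $\mathbb C[x,s]$ in $L$, we obtain a finitely generated algebra $A$ such that
$$A\text{ is étale over }\mathbb C[x,s],\qquad xA\text{ is prime},\qquad A_{(x)}=O.$$
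Further localization puts any given finite subset of $O$ in $A$. Multiplying the $y_i$ by a power of $x$ preserves Hypothesis 2.3. So we may assume that $y_i\in A$ and $\theta s_i\in A[1/x]$.

Let $V$ be the smooth complex variety with coordinate ring $A$, and let $V_\zeta$ be its fibre $x=\zeta$. The fibre $V_0$ is irreducible, with function field $\bar L$. Since $K$ is algebraically closed in $L$, all but finitely many fibres are nonempty and irreducible. The derivation $\theta$ is a regular vector field $v$ on $V\setminus V_0$.

The residue of $\det(\partial\sigma s_i/\partial s_j)$ is the Jacobian of the algebraically independent elements $\bar\sigma\bar s_i$, so it is nonzero. Choose $h\in A\setminus xA$ such that $\sigma A\subset A[1/h]$ and this determinant is a unit of $A[1/h]$. On $U=\{h\ne0\}$ we get a morphism
$$\varphi:U\to V,\qquad g\circ\varphi=\sigma g.$$
The map $(x,\sigma s):U\to\mathbb C^{n+1}$ is étale. Hence $\varphi$ is étale off $V_0$, and so is its restriction $U\cap V_0\to V_0$.

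The next lemma completes the proof of Theorem 3.1.

**Lemma 3.5.** *Let $\bar R\subset\bar L$ be the ring generated by the $\bar\sigma^i(\bar g)$, for $i\ge0$ and $g\in A[1/h]$.*

(i) *We have $\tau(A[1/h])\subset\bar R[[x]]$.*

(ii) *Let $Z_k$, $k\ge k_0$, be germs at $0$ of holomorphic sections of $x:U\to\mathbb C$, with $\varphi(Z_k(x))=Z_{k+1}(x^p)$. Put $b_k=Z_k(0)$. Then the elements of $\bar R$ are regular at $b_k$, and*
$$g(Z_k(x))=\sum_j a_j(g)(b_k)\,x^j\qquad(g\in A[1/h]).$$

**Proof.** We use the fact that $A[1/h]$ is étale over $\mathbb C[x,\sigma s]$. For a $\mathbb C$-algebra $S$, a $\mathbb C[x]$-homomorphism $A[1/h]\to S[x]/(x^b)$ is determined by its reduction modulo $x$ and by the images of the $\sigma s_i$. Any images compatible with the reduction occur.

Assertion (i) holds modulo $x$. If it holds modulo $x^b$, then $\tau(\sigma s_i)=\Sigma\tau(s_i)$ has coefficients in $\bar R$ modulo $x^{pb}$. Existence over $\bar R$ and uniqueness over $E$ then give (i) modulo $x^{pb}$.

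In (ii), all the points $b_{k+i}=\varphi^i(b_k)$ lie in $U$. This gives regularity, and also $(\bar\sigma a)(b_k)=a(b_{k+1})$ for $a\in\bar R$. The two sides of the formula are homomorphisms that agree modulo $x$. If they agree modulo $x^b$ for all $k$, they agree on the $\sigma s_i$ modulo $x^{pb}$. They then agree modulo $x^{pb}$. ∎

## 4. Typical orbits

For $Q\in V$ write $Q_k=\varphi^k(Q)$ and $x_k=x(Q)^{p^k}$. "Almost every" refers to Lebesgue measure. The main result of this part says that almost every orbit behaves like the generic point of $V_0$.

**Theorem 4.1.** *Let $g\in L^*$. For almost every $Q\in V$ with $0<|x(Q)|<1$, all the $Q_k$ are defined and lie in $U$, the function $g$ is regular and nonzero at each of them, and*
$$\log|g(Q_k)|=\xi(g)\log|x_k|+o(p^k).$$

### 4.1. Concentration on the fibres

We give each fibre the flat metric pulled back by $s$. A *domain* is a connected, relatively compact open subset of a fibre with smooth boundary.

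**Lemma 4.2.** *Let $W$ be a domain. There is a constant $C_W$ with the following property. Let $g\in L^*$, let $\zeta$ lie outside a finite set depending on $g$, and let $\iota:W\to V_\zeta$ be holomorphic with $s\circ\iota=s$. If $\mu$ is a median of $u=\log|g\circ\iota|$ on $W$, then for all $T>0$,*
$$\operatorname{vol}\{|u-\mu|>T\}\le C_W\,\frac{\deg g}{T}.$$

**Proof.** Fix all the coordinates $s_j$ but one, say $s_i$, at generic values. This defines a curve in $W$. The fibres of $s$ have bounded cardinality. So by Lemma 2.2(ii), $g\circ\iota$ takes all but finitely many values at most $C\deg g$ times on this curve.

Put $u_T=\min(\max(u-\mu,0),T)$. Apply the area formula to $\log(g\circ\iota)$, viewed as a map to the cylinder $\mathbb C/2\pi i\mathbb Z$. It bounds the integral of $|\partial u_T/\partial s_i|^2$ over the curve by $CT\deg g$. Integrating in the other coordinates and summing over $i$ gives
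$$\int_W|\nabla u_T|^2\le CT\deg g.$$

The function $u_T$ is bounded, and locally Lipschitz outside an analytic set of complex codimension at least two. Hence it lies in the Sobolev space $H^1(W)$. It vanishes on at least half of $W$, so Poincaré's inequality gives $\int_Wu_T^2\le CT\deg g$. This bounds the volume of $\{u>\mu+T\}$ as required. The same argument applies to $-u$. ∎

**Proof of Theorem 4.1.** The conditions other than the estimate exclude only countably many hypersurfaces. Preimages of null sets under $\varphi^j$ are null, and the estimate for $Q_j$ implies the estimate for $Q$. So it suffices to treat points with $|x(Q)|$ small.

Choose a small ball $B\Subset U\cap V_0$, with $\varphi$ injective near its closure. Choose a domain $W\subset V_0$ containing the closures of $B$ and $\varphi(B)$. Since $(x,s)$ is étale, for small $\zeta$ there are maps $\iota_\zeta:W\to V_\zeta$, holomorphic in all variables, with $s\circ\iota_\zeta=s$ and $\iota_0=\mathrm{id}$. On $B$ we have
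$$\varphi\circ\iota_\zeta=\iota_{\zeta^p}\circ\varphi_\zeta,$$
where $\varphi_\zeta:B\to W$ is injective, with Jacobian bounded below uniformly in $\zeta$.

Let $\mu(g,\zeta)$ be a median of $\log|g\circ\iota_\zeta|$ on $W$. In what follows we discard countably many $\zeta$, so that Lemma 4.2 applies to all the $\sigma^jg$ on all the fibres $V_{\zeta^{p^i}}$.

On $B$, the function $\log|(\sigma g)\circ\iota_\zeta|$ equals $\log|g\circ\iota_{\zeta^p}|\circ\varphi_\zeta$. Take $T=C\deg g$ with $C$ large. By Lemma 4.2, there is a point of $B$ where this function is within $T$ of both $\mu(\sigma g,\zeta)$ and $\mu(g,\zeta^p)$. Hence
$$|\mu(\sigma g,\zeta)-\mu(g,\zeta^p)|\le C\deg g,$$
with $C$ independent of $g$ and $\zeta$. Applying this to the $\sigma^jg$ and summing gives
$$\mu(\sigma^kg,\zeta)=\mu(g,\zeta^{p^k})+O(d^k).$$

As $\zeta'\to0$, the function $(x^{-\xi(g)}g)\circ\iota_{\zeta'}$ converges almost everywhere on $W$ to a nonzero rational function. So $\mu(g,\zeta')=\xi(g)\log|\zeta'|+O(1)$. Therefore
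$$\mu(\sigma^kg,\zeta)=\xi(g)p^k\log|\zeta|+O(d^k).$$

The connected fibre $V_\zeta$ is exhausted by domains $W'$ containing $\iota_\zeta(W)$. By the same comparison, the median of $\log|\sigma^kg|$ on $W'$ is within $O(d^k)$ of $\mu(\sigma^kg,\zeta)$. Fix $d_1$ with $d<d_1<p$. By Lemma 4.2, the subset of $W'$ where
$$\big|\log|\sigma^kg|-\xi(g)p^k\log|\zeta|\big|>d_1^k$$
has volume $O((d/d_1)^k)$. The Borel–Cantelli lemma and Fubini's theorem finish the proof. ∎

### 4.2. Stable curves

Write $s_i=G_i(x,y)/G_0(x,y)$ with polynomials $G_i$. Let $\mathcal A\subset\bar R$ be the countable ring generated by the coefficients $a_j(y_i)$. Fix a countable set $\mathcal S\subset L^*$ containing:

- the elements $P_0(x,y)$, $G_0(x,y)$ and $s_1,\dots,s_n$;
- a finite set of generators of the $\mathbb C$-algebra $A[1/h]$;
- for each nonzero $a\in\mathcal A$, two elements $g_1,g_2\in A\setminus xA$ with $a=\bar g_1/\bar g_2$.

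Call $Q$ *typical* if the conclusion of Theorem 4.1 holds for every $g\in\mathcal S$. Almost every point with $0<|x|<1$ is typical. Put $\lambda_k=1/|x_k|$, so that $\lambda_{k+1}=\lambda_k^p$.

**Proposition 4.3.** *Let $Q$ be typical. For all large $k$ there are holomorphic sections $Z_k:\{|x|<\lambda_k^{-1/2}\}\to U$ with*
$$Z_k(x_k)=Q_k,\qquad \varphi(Z_k(x))=Z_{k+1}(x^p).$$
*They have two further properties.*

(i) *For each nonzero $a\in\mathcal A$, we have $\log|a(b_k)|=o(p^k)$, where $b_k=Z_k(0)$.*

(ii) *Let $\gamma$ be a holomorphic disc with $\gamma(0)=Q$ and $x(\gamma(t))=x(Q)e^t$. Suppose there are $\varepsilon',\kappa>0$ such that, for all large $k$, the map $(\sigma^ks)\circ\gamma$ is holomorphic on $|t|<\varepsilon'$ and stays within $\lambda_k^{-\kappa}$ of $s(Q_k)$. Then, for large $k$,*
$$\varphi^k(\gamma(t))=Z_k(x_ke^{p^kt})\quad\text{near }t=0.$$

**Proof.** *Charts.* The chosen generators of $A[1/h]$ have modulus at most $\lambda_k^{o(1)}$ at $Q_k$. Their derivatives with respect to $x$ and $s$ are fixed polynomials in these generators. By Cauchy's existence theorem, the local inverse of $(x,s)$ at $Q_k$ extends to a map $\chi_k$ into $U$, defined on a polydisc of radius $\lambda_k^{-o(1)}$ around $(x_k,s(Q_k))$. On this polydisc each fixed element of $A[1/h]$ is bounded by $\lambda_k^{o(1)}$.

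Put $\Phi_k=(\sigma s)\circ\chi_k$. Its derivatives of order at most two, and the inverse of $\partial\Phi_k/\partial s$, are bounded by $\lambda_k^{o(1)}$. Fix $0<\kappa\le1/3$, and let $\Pi_k(\kappa)$ be the concentric polydisc of radius $\lambda_k^{-\kappa}$. For large $k$, uniqueness of lifts gives
$$\varphi\circ\chi_k=\chi_{k+1}(x^p,\Phi_k)\quad\text{on }\Pi_k(\kappa).$$
Let $J_k$ be the value of $\partial\Phi_k/\partial s$ at the centre. Then $\|J_k^{-1}\partial\Phi_k/\partial s-I\|\le1/2$ on $\Pi_k(\kappa)$. In particular, on that polydisc,
$$\|s-s'\|\le\lambda_k^{o(1)}\,\|\Phi_k(x,s)-\Phi_k(x,s')\|. \tag{3}$$

*Existence.* Let $\mathcal G_k$ be the set of holomorphic maps $\eta$ on $|x|<\lambda_k^{-1/2}$ such that
$$\eta(x_k)=s(Q_k),\qquad\|\eta-s(Q_k)\|\le\lambda_k^{-1/3}.$$
It is compact by Montel's theorem. For $\eta\in\mathcal G_{k+1}$ and $|x|<\lambda_k^{-1/2}$ we have
$$\|\Phi_k(x,s(Q_k))-\eta(x^p)\|\le\lambda_k^{-1/2+o(1)}+\lambda_k^{-2/3}.$$
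So $s\mapsto s-J_k^{-1}(\Phi_k(x,s)-\eta(x^p))$ is a contraction of the polydisc $\|s-s(Q_k)\|\le\lambda_k^{-1/3}$ into itself. Its fixed point, as a function of $x$, belongs to $\mathcal G_k$.

This defines continuous maps $\mathcal G_{k+1}\to\mathcal G_k$, whose inverse limit is nonempty. We obtain $\eta_k\in\mathcal G_k$ with $\Phi_k(x,\eta_k(x))=\eta_{k+1}(x^p)$. Put $Z_k(x)=\chi_k(x,\eta_k(x))$.

*Proof of* (i). For $g\in\mathcal S\cap(A\setminus xA)$ we have $|g(Q_k)|=\lambda_k^{o(1)}$ and $|g(b_k)-g(Q_k)|\le\lambda_k^{-1/3+o(1)}$. Apply this to the elements $g_1,g_2$ attached to $a$.

*Proof of* (ii). Put $x_k(t)=x_ke^{p^kt}$ and $\tilde\eta_k=(\sigma^ks)\circ\gamma$. We may decrease $\kappa$ and $\varepsilon'$ so that $\kappa\le1/3$ and $|x_k(t)|<\lambda_k^{-1/2}$ for $|t|<\varepsilon'$. The identity
$$\tilde\eta_{k+1}(t)=\Phi_k(x_k(t),\tilde\eta_k(t))$$
holds near $0$, hence on $|t|<\varepsilon'$. The maps $\eta_k(x_k(t))$ satisfy the same recursion.

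By (3), the differences $\delta_k=\|\tilde\eta_k(t)-\eta_k(x_k(t))\|$ satisfy $\delta_k\le\lambda_k^{\kappa/2}\delta_{k+1}$ for large $k$. Since $\prod_{j<l}\lambda_j\le\lambda_l$ and $\delta_l\le2\lambda_l^{-\kappa}$, we get $\delta_k\le2\lambda_l^{-\kappa/2}$ for every $l>k$. So $\delta_k=0$. ∎

## 5. Hypertranscendence of solutions of Mahler equations

### 5.1. Periodic discs

A *periodic disc* of radius $\varepsilon$ is a holomorphic map $\gamma$ from a neighbourhood of $|t|\le\varepsilon$ to $V$ with the following properties:

- the centre $\gamma(0)$ is typical, and $x(\gamma(t))=x(\gamma(0))e^t$;
- for all large $k$ and all $g\in A$, the meromorphic function $(\sigma^kg)\circ\gamma$ has period $2\pi i/p^k$.

The differential equation provides a periodic disc that crosses the unit circle.

**Proposition 5.1.** *There is a periodic disc $\gamma$, of radius $\varepsilon\le1$, whose centre $Q$ satisfies $-\varepsilon/100<\log|x(Q)|<0$.*

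**Proof.** Choose a point of $V$ with $|x|=1$. It has a neighbourhood $\Omega$ on which the flow $\exp(\alpha v)$ is defined for all complex $\alpha$ with $|\alpha|<\alpha_0$. The flow multiplies $x$ by $e^\alpha$.

By Fubini's theorem, there is a typical point $Q'\in\Omega$ with $-\alpha_0/2<\log|x(Q')|<0$ such that $\exp(\alpha v)Q'$ is typical for almost every $\alpha$ with $|\alpha|<\alpha_0$ and $|x(Q')e^\alpha|<1$.

Let $Z'_k$, $k\ge k_0$, be the stable curves of $Q'$, and put $x'_k=x(Q')^{p^k}$. The map $\varphi^{k_0}$ is a local biholomorphism at $Q'$. Pulling back $Z'_{k_0}$ gives a disc $\gamma'$ in $\Omega$, centred at $Q'$ and of some radius $\varepsilon\le1$. Its points have their whole orbit in $U$, it satisfies $x(\gamma'(t))=x(Q')e^t$, and
$$\varphi^k(\gamma'(t))=Z'_k(x'_ke^{p^kt})\qquad(k\ge k_0).$$

For $g\in A$ and $k\ge k_0$, consider the meromorphic function
$$H(\alpha,t)=(\sigma^kg)\big(\exp(\alpha v)\gamma'(t)\big).$$
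It is holomorphic along $\alpha=0$. Since $\theta^j\sigma^k=p^{jk}\sigma^k\theta^j$,
$$\partial_\alpha^jH(0,t)=p^{jk}\,(\theta^jg)\big(Z'_k(x'_ke^{p^kt})\big).$$
All these derivatives have period $2\pi i/p^k$. By analytic continuation, $H$ has this period in $t$ for $|\alpha|<\alpha_0$.

Now choose $\alpha$ such that $Q=\exp(\alpha v)Q'$ is typical and $-\varepsilon/100<\log|x(Q)|<0$. Put $\gamma=\exp(\alpha v)\circ\gamma'$. The function $\sigma^kg$ is regular at $Q$, so $H$ restricts to the meromorphic function $(\sigma^kg)\circ\gamma$, which is therefore periodic. ∎

Periodicity limits the number of poles, because each pole is repeated about $p^k$ times.

**Lemma 5.2.** *Let $0<\varepsilon\le1$ and $\kappa>0$, and let $k$ be large in terms of $\varepsilon$. Let $f,f_0$ be holomorphic on $|t|<\varepsilon$, with*
$$|f|,|f_0|\le e^{\kappa p^k},\qquad|f_0(0)|\ge e^{-\kappa p^k}.$$
*Suppose that $u=f/f_0$ has period $2\pi i/p^k$, and extend $u$ periodically to the strip $|\operatorname{Re}t|\le\varepsilon/4$.*

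(i) *Modulo the period, $u$ has at most $40\kappa/\varepsilon$ poles in the strip, counted with multiplicity.*

(ii) *Let $q$ be entire with the same period, and let $\kappa'\ge0$. Suppose that $qu$ has no pole in the strip and that $|q|\le e^{\kappa'p^k}$ on $|t|\le\varepsilon/4$. Then $|qu|\le e^{(9\kappa+3\kappa')p^k}$ for $|\operatorname{Re}t|\le\varepsilon/10$.*

**Proof.** By Jensen's formula, $f_0$ has at most $2\kappa p^k/\log2$ zeros in $|t|\le\varepsilon/2$. Each pole of $u$ in the strip has at least $\varepsilon p^k/13$ translates in that disc. This gives (i).

On the circle $|t|=\varepsilon/4$, the mean of $\log^+(1/|f_0|)$ is at most $2\kappa p^k$. So the mean of $\log^+|qu|$ is at most $(3\kappa+\kappa')p^k$. Poisson's formula bounds $\log|qu|$ on $|t|\le\varepsilon/8$ by three times this quantity. Periodicity gives (ii). ∎

### 5.2. Proof of Theorem 2.4

Let $\gamma,\varepsilon,Q$ be given by Proposition 5.1, and let $Z_k$ be the stable curves of $Q$. The recursion $\mathbf y_{k+1}=\mathbf P(x^{p^k},\mathbf y_k)$ and the inequality $d<p$ show that, on each compact subset of $V$,
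$$\|\mathbf y_k\|\le e^{Cp^k}. \tag{4}$$
By (2) and Theorem 4.1, at every typical point,
$$\log|\pi_k|=\frac{\xi(P_0(x,y))}{p-d}\,p^k\log|x|+o(p^k). \tag{5}$$

**Step 1: the disc $\gamma$ lies on a stable curve.** Let $l$ bound the degrees in $y$ of $G_0,\dots,G_n$. Put
$$f_{k,i}=\pi_k^{\,l}\,\sigma^k\big(G_i(x,y)\big),\qquad\text{so that}\qquad\sigma^ks_i=f_{k,i}/f_{k,0}.$$
Each $f_{k,i}$ is a fixed polynomial in $x^{p^k}$ and $\mathbf y_k$. It is therefore regular on $V$ and satisfies a bound like (4).

Since $\xi(s_i)=0$, formula (5) and Theorem 4.1 provide a real number $\beta$ such that
$$p^{-k}\log|f_{k,i}|-\beta\log|x|\longrightarrow0\qquad(0\le i\le n)$$
at every typical point. These functions are plurisubharmonic on $\{0<|x|<1\}$ and locally uniformly bounded above. Their positive parts tend to $0$ in $L^1_{\mathrm{loc}}$. By the sub-mean value inequality, the positive parts tend to $0$ uniformly on compact sets.

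Fix $0<\varepsilon'<|\log|x(Q)||$, and put $\kappa=\varepsilon'/400$. Divide $f_{k,i}\circ\gamma$ and $f_{k,0}\circ\gamma$ by $\exp(\beta p^k(\log x(Q)+t))$. For large $k$, the resulting functions satisfy the hypotheses of Lemma 5.2 on $|t|<\varepsilon'$.

Hence $u=(\sigma^ks_i)\circ\gamma$ has no pole in the strip, and $|u|\le e^{9\kappa p^k}$ for $|\operatorname{Re}t|\le\varepsilon'/10$. The coefficient of $e^{jp^kt}$ in its Fourier expansion has modulus at most $\exp((9\kappa-|j|\varepsilon'/10)p^k)$. Summing over $j\ne0$ gives, for large $k$,
$$|u(t)-u(0)|\le e^{-\varepsilon'p^k/50}\qquad(|t|<\varepsilon'/20).$$
Proposition 4.3(ii) now shows that, for large $k$,
$$\varphi^k(\gamma(t))=Z_k(x_ke^{p^kt})\quad\text{near }t=0. \tag{6}$$

**Step 2: continuation to large discs.** Fix one of the generators $y_i$, and write $a_j=a_j(y_i)$. By Lemma 3.5,
$$Y_k(x):=y_i(Z_k(x))=\sum_{j\ge0}a_j(b_k)x^j\qquad(|x|<\lambda_k^{-1/2}).$$

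By (4) and (5), Lemma 5.2 applies on $|t|<\varepsilon$ to $f=(\pi_k\sigma^ky_i)\circ\gamma$ and $f_0=\pi_k\circ\gamma$, with a constant $\kappa$ independent of $k$. The quotient $f/f_0$ is a meromorphic function of $x=x_ke^{p^kt}$ on the annulus $|\log|x/x_k||\le\varepsilon p^k/4$. By (6), it agrees with $Y_k$ near $x_k$.

So $Y_k$ extends meromorphically to the disc $|x|\le|x_k|e^{\varepsilon p^k/4}$. It has at most $m$ poles there, where $m=\lfloor40\kappa/\varepsilon\rfloor$ does not depend on $k$.

Choose a polynomial $q_k=\sum_{l=0}^mq_{k,l}x^l$ that clears these poles, with $\max_l|q_{k,l}|=1$. Lemma 5.2(ii) gives $|q_kY_k|\le e^{Cp^k}$ on the circle of radius $|x_k|e^{\varepsilon p^k/10}$. Because $\log|x(Q)|>-\varepsilon/100$, this radius exceeds $e^{\varepsilon p^k/20}$. Cauchy's inequalities yield
$$\Big|\sum_{l=0}^mq_{k,l}\,a_{j-l}(b_k)\Big|\le e^{(C-j\varepsilon/20)p^k}\qquad(j\ge m), \tag{7}$$
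with $C$ independent of $j$ and $k$.

**Step 3: rationality.** Fix an integer $M>20C/\varepsilon$, and consider the Hankel matrix
$$H_M=(a_{M+j+l})_{0\le j,l\le m},$$
whose entries lie in $\mathcal A$. By (7), $H_M(b_k)$ sends the vector $(q_{k,m},\dots,q_{k,0})$, of norm one, to a vector of norm at most $e^{(C-M\varepsilon/20)p^k}$. By Proposition 4.3(i), the entries of $H_M(b_k)$ are bounded by $e^{o(p^k)}$. Multiplying by the adjugate matrix gives
$$|\det H_M(b_k)|\le e^{(C-M\varepsilon/20+o(1))p^k}.$$
The constant $C-M\varepsilon/20$ is negative. Proposition 4.3(i), applied to $\det H_M\in\mathcal A$, therefore forces $\det H_M=0$.

A power series over a field is rational if, for one value of $m$, these determinants vanish for all large $M$ [K, Ch. V, §5, Lemma 5]. Hence $\tau(y_i)\in\bar L(x)$. Theorem 3.1(3) gives $y_i\in K$. This holds for every $i$, so $L=K$. Theorems 2.4, 2.1, 1.1 and 1.2 are proved. ∎

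### 5.3. Application

Condition (1) also bounds the rational solutions, so hypertranscendence reduces to a finite check.

**Corollary 5.3.** *In Theorem 1.1, let $e$ be the larger of the degrees of $R_0$ and $R_1$ in $x$. Then $f$ is hypertranscendental unless it is a rational function of degree at most*
$$\frac{e}{p^r-\sum_{i<r}e_ip^i}.$$

**Proof.** If $f$ is rational of degree $D$, comparing degrees in its equation gives $p^rD\le e+D\sum e_ip^i$. ∎

**Examples.** In each case the equation determines the series recursively from its constant term.

1. The solution $f=x+x^6+x^9+2x^{21}+\cdots$ of the Hénon-type equation
$$f(x)=x+f(x^3)^2+f(x^9)$$
is hypertranscendental. The bound of Corollary 5.3 is $1/2$, and $f$ is not constant.

2. The solution $f=1+x+x^2+O(x^4)$ of the Lyness-type equation
$$f(x)f(x^4)=x+f(x^2)$$
is hypertranscendental. The bound is $1$. The only function of degree one beginning with $1+x+x^2$ is $1/(1-x)$, whose coefficient of $x^3$ is not zero.

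3. For all $p,r\ge2$, the solution in $x\mathbb C[[x]]$ of
$$f(x)=x+f(x^p)f(x^{p^2})\cdots f(x^{p^r})$$
is hypertranscendental. The bound is at most $1$, while $f=x+O(x^3)$ and $f\ne x$.

By Theorem 2.1, any rational expression in $x$, in finitely many admissible series for the same $p$, and in their derivatives is again rational or hypertranscendental. This applies to the series above together with all linear $p$-Mahler functions.
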